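\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\meet{\wedge}
\newcommand\res{\mathbin{\upharpoonright}}
\newcommand\Acal{\mathcal{A}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Jcal{\mathcal{J}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\Ucal{\mathcal{U}}
\newcommand\Vcal{\mathcal{V}}
\newcommand\Wcal{\mathcal{W}}
\newcommand\p{\mathbb{P}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\BPFA{\textsf{BPFA}}
\newcommand\sg{\operatorname{sg}}
\newcommand\Ht{\operatorname{ht}}
\renewcommand\emptyset{\varnothing}

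\begin{document}

\title[Uncountable relations of finite VC dimension]{A canonical Ramsey theorem for the \\ uncountable relations of finite VC dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\BPFA$ implies that every finite coloring of the pairs from $\omega_1$ which has finite VC dimension is determined, on some uncountable set, by three linear orders: a well order, a real order, and an Aronszajn order. This extends the five element basis theorem from linear orders to all binary relations without the independence property, and it characterizes the colorings which have such a canonical form. It follows that a symmetric coloring of finite VC dimension takes at most four values on some uncountable set, which is optimal. It also follows that, up to having a common uncountable substructure, there are exactly ten basic uncountable graphs of finite VC dimension, ten tournaments, and eighteen partial orders. The proof combines a regularity theory for uncountable VC classes with a zero-one law for colorings of Aronszajn trees.
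\end{abstract}

\maketitle

\section{Introduction}

The earliest counterexamples to Ramsey's theorem at $\omega_1$ were built from linear orders. Sierpi\'nski \cite{Si} compared a well order with a real order to obtain a $2$-coloring of pairs with no uncountable homogeneous set. Galvin and Shelah \cite{GS}, again using uncountable linear orders, found a coloring which takes four values on every uncountable set. By a quite different method, Todor\v{c}evi\'c \cite{T87} then replaced four by $\omega_1$. His theorem rules out a Ramsey theory for arbitrary binary relations on $\omega_1$, no matter what axioms are added to $\textsf{ZFC}$.

For linear orders, on the other hand, forcing axioms give a complete Ramsey theory. An uncountable linear order is \emph{Aronszajn} if it contains no copy of $\omega_1$, of $\omega_1^*$, or of an uncountable set of reals. It is \emph{Countryman} if its square is a countable union of chains. Shelah \cite{Sh} constructed a Countryman line $C$. Such a line is Aronszajn, and no uncountable order embeds into both $C$ and its converse $C^*$. Building on work of Baumgartner \cite{Bau} and of Abraham and Shelah \cite{AS}, Moore \cite{M} derived the following theorem from the Proper Forcing Axiom. Krueger and Moore \cite{KM} recently showed that the bounded axiom $\BPFA$ of \cite{GoS} is enough.

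\begin{thm}[\cite{M,KM}] \label{five}
Assume $\BPFA$. If $X \subseteq \Rbb$ has size $\omega_1$ and $C$ is a Countryman line, then $X$, $\omega_1$, $\omega_1^*$, $C$, and $C^*$ form a basis for the uncountable linear orders.
\end{thm}

This raises the problem of locating the border between the two phenomena. Which binary relations obey a basis theorem of this kind, and which can be as complicated as Todor\v{c}evi\'c's coloring? In this paper we show that the relevant dividing line is the independence property.

A coloring $c : X \times X \to k$, where $k$ is finite, \emph{shatters} a set $A \subseteq X$ if for some color $i$, every subset of $A$ has the form $\{ y \in A : c(x,y) = i \}$ with $x \in X$. It has \emph{finite VC dimension} if there is a finite bound on the size of the sets which it shatters. A relation is identified with its characteristic function. Linear orders have finite VC dimension. So do partial orders of finite order dimension, semialgebraic relations over any real closed field, and more generally all relations defined by NIP formulas (see \cite{Sim}).

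A \emph{basic triple} on a set $X$ consists of a well order $<_0$ of type $\omega_1$, an order $<_1$ which embeds into $\Rbb$, and an Aronszajn order $<_2$. For distinct $x, y \in X$, let $\sg(x,y) \in \{+,-\}^3$ record for which $i$ we have $x <_i y$. A coloring $c$ is \emph{canonical on $Y$} if for distinct $x, y \in Y$, the value $c(x,y)$ depends only on $\sg(x,y)$.

\begin{thm} \label{main}
Assume $\BPFA$ and fix any basic triple on a set $X$. Every finite coloring of $X \times X$ which has finite VC dimension is canonical on an uncountable set.
\end{thm}

A canonical coloring has finite VC dimension, so the theorem is a characterization.

\begin{cor} \label{dichotomy}
Assume $\BPFA$ and fix a basic triple on $X$. For every finite coloring $c$ of $X \times X$, exactly one of the following holds:
\begin{enumerate}
\item $c$ is canonical on some uncountable set;
\item $c$ has infinite VC dimension on every uncountable set.
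\end{enumerate}
\end{cor}

In particular, the four colors of Galvin and Shelah are the most that can be achieved without the independence property, however large the VC dimension is allowed to be.

\begin{cor} \label{four}
Assume $\BPFA$. Every finite coloring of $[\omega_1]^2$ which has finite VC dimension takes at most four values on the pairs from some uncountable set. The number four cannot be lowered.
\end{cor}

Call two structures \emph{near} if they have isomorphic uncountable induced substructures, and \emph{far} otherwise.

\begin{cor} \label{counts}
Assume $\BPFA$. There are ten uncountable graphs of finite VC dimension such that every uncountable graph of finite VC dimension is near one of them. Moreover, ten is the largest size of a pairwise far family of such graphs. The same statements hold for tournaments with ten, for partial orders with eighteen, and for linear orders with five.
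\end{cor}

Theorem \ref{main} can also be read as an existence theorem for indiscernibles. Given finitely many NIP formulas $\varphi(x,y)$, any $\omega_1$-sequence of tuples has an uncountable subsequence on which their truth values depend only on the three orders. By contrast, Kaplan and Shelah \cite{KS} showed that NIP is of no help in extracting sequences which are indiscernible for all formulas simultaneously.

The proof of Theorem \ref{main} uses Theorem \ref{five}. Represent the Aronszajn order and the real order by trees, so that two points have a meet in each tree. We first make the coloring locally constant (Section \ref{local section}), then make it a function of the two meets (Sections \ref{regularity section} and \ref{meet section}), and finally remove the dependence on the meets (Section \ref{elimination section}). The middle step is the main one. A coloring may realize uncountably many types over a countable set, so its types do not form an $\omega_1$-tree. We show that suitable \emph{averages} of types are nevertheless uniformly approximated by the nodes of a single $\omega_1$-tree. A zero-one law for that tree controls the average color between a forcing condition and its copy, and a random choice then gives exact control.

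Several tools are taken from earlier work. The use of models as side conditions, including the argument of Lemma \ref{product}, follows Todor\v{c}evi\'c \cite{T89}. The zero-one law is a form of Moore's Key Lemma \cite{M}. We obtain it from the statement $\varphi$ of K\"onig, Larson, Moore, and Veli\v{c}kovi\'c \cite{KLMV}, and the preservation theorems of \cite{KM} are what make $\BPFA$ sufficient. The averaging is in the spirit of regularity lemmas for VC classes \cite{LS} and of smooth measures in NIP theories \cite{Sim}.

\bigskip

\emph{Terminology and notation:}
We use $\BPFA$ in Bagaria's form \cite{Bag}: a $\Sigma_1$-statement with parameters in $H(\omega_2)$ is true if it can be forced by a proper poset. It implies that Aronszajn trees are special. A \emph{subtree} is an uncountable downwards closed set. For incomparable sequences $s$ and $t$, $\Delta(s,t)$ is the first place where they differ and $s \meet t = s \res \Delta(s,t)$. The words \emph{left} and \emph{right} refer to the lexicographic order.

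If $c : X \times X \to 2$, the \emph{row} of $a$ is $R_a = \{ y : c(a,y) = 1 \}$ and the \emph{column} of $a$ is $\{ x : c(x,a) = 1 \}$. The \emph{cells} of sets $G_1,\ldots,G_j \subseteq X$ are the $2^j$ intersections formed by taking each $G_i$ or its complement. If $c$ has finite VC dimension, then so does its transpose, and there is a finite bound on the number of rows and columns which can have all their cells nonempty. Finite VC dimension is preserved by Boolean combinations. See \cite{Sim} for these facts and for the Sauer--Shelah lemma. A set $G$ \emph{splits} $B$ if $B \cap G$ and $B \setminus G$ are both nonempty, and \emph{cuts} $B$ if they are both uncountable.

Until Section \ref{main section}, fix a special Aronszajn tree $T \subseteq {}^{<\omega_1}2$, pairwise incomparable nodes $t_x \in T$ with $\Ht(t_x) \ge x$, and distinct reals $r_x \in {}^\omega 2$, for $x \in \omega_1$. We call $t_x \meet t_y$ the \emph{tree meet} and $r_x \meet r_y$ the \emph{real meet} of $x$ and $y$. Write $x <_T y$ if $t_x$ is to the left of $t_y$, $x <_R y$ if $r_x$ is to the left of $r_y$, and $x \prec y$ if both hold. If $X \subseteq \omega_1$ and $t \in T_\nu$, the set $X_t = \{ x \in X : t \subseteq t_x \}$ is a \emph{$\nu$-cone}.

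\section{Side Conditions} \label{side section}

We will use four proper forcings of a common form. This section collects what they share. Let $X \subseteq \omega_1$ be uncountable and let $\Jcal$ be a proper $\sigma$-ideal on $X$ containing the singletons. Sets in $\Jcal$ are \emph{null} and other subsets of $X$ are \emph{positive}. Unless another ideal is named, $\Jcal$ is the ideal of countable sets.

A \emph{model} is a countable elementary submodel $N$ of $(H(\omega_2),\in,\Jcal)$ which contains the objects fixed so far; these can always be coded by one member of $H(\omega_2)$. Its \emph{level} is $\delta_N = N \cap \omega_1$. Let
\[
N^+ = \{ f(\delta_N) : f \in N \text{ is a function on } \omega_1 \}.
\]
By the Tarski--Vaught test, $N^+$ is a model which includes $N \cup \{ \delta_N \}$. If $N \in N'$, then $N^+ \subseteq N'$.

\begin{defn}
A \emph{configuration} is a pair $p = (a_p,\Ncal_p)$, where $a_p \subseteq X$ is finite and $\Ncal_p$ is a finite $\in$-chain of models, such that:
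\begin{enumerate}
\item if $x < y$ are in $a_p$, then $x < \delta_N \le y$ for some $N \in \Ncal_p$;
\item if $N \in \Ncal_p$ and $x \in a_p \setminus N$, then $x$ belongs to no null set in $N^+$.
\end{enumerate}
Configurations are ordered by coordinatewise reverse inclusion. The \emph{trace} of $p$ is $(a_p, \{ \delta_N : N \in \Ncal_p \})$.
\end{defn}

Let $\p$ be a set of configurations. We will always assume that $\p$ contains every configuration with at most one point, and that $(a_p,\Ncal_p \cup \{N\}) \in \p$ whenever $N$ is a model and $p \in \p \cap N$. Both properties will be evident in the applications.

\begin{defn}
An \emph{amalgamation problem} for $\p$ is a triple $(M,p,Z)$ such that:
\begin{enumerate}
\item $M$ is a countable elementary submodel of a large $H(\theta)$ containing $\p$, $\Jcal$, and the fixed objects, and $N = M \cap H(\omega_2)$ is in $\Ncal_p$;
\item $p \in Z \subseteq \p$ and $Z \in M$;
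\item each $q \in Z$ has the same number of points and of models as $p$, and has a model $N_q$ with $(a_q \cap N_q, \Ncal_q \cap N_q) = (a_p \cap N, \Ncal_p \cap N)$.
\end{enumerate}
A \emph{solution} is a condition $q \in Z \cap M$ such that the coordinatewise union $p \cup q$ is in $\p$.
\end{defn}

Note that $p \cup q$ is a configuration for every $q \in Z \cap M$.

\begin{lem} \label{proper}
If every amalgamation problem for $\p$ has a solution, then $\p$ is proper and some condition forces that $\bigcup \{ a_p : p \in \dot G \}$ is uncountable.
\end{lem}

\begin{proof}
Let $M$ and $N$ be as above and suppose that $N \in \Ncal_p$. Given a dense set $D \in M$, extend $p$ into $D$ and let $Z$ consist of the members of $D$ satisfying (3). A solution is a member of $D \cap M$ compatible with $p$. So every condition containing $N$ is $(M,\p)$-generic, and $\p$ is proper. Choose $x \in X$ outside all null sets in $N^+$. Then $(\{x\},\{N\})$ is generic and forces that the union is not contained in $M$.
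\end{proof}

Given an amalgamation problem, we always write $N = M \cap H(\omega_2)$ and $\delta = \delta_N$. The common part in (3) is the \emph{root}, and the rest of $q \in Z$ is its \emph{tail}. Let $\delta_q$ be the level of $N_q$, let $x^q_0 < \cdots < x^q_{n-1}$ be the tail points of $q$, and let $x_i = x_i^p$. The case $n = 0$ is trivial. The same notation applies to traces. The set $\tilde Z$ of traces of members of $Z$ belongs to $N$. The set $\tilde Z \cap N$ consists of those traces which involve only ordinals below $\delta$, and each of them is the trace of a member of $Z \cap M$.

We are free to shrink $Z$ within $M$. Choose $\gamma < \delta$ above the root levels, the heights of $t_x$ for root points $x$, and those $\Delta(t_x,t_y)$ with $x,y \in a_p$ which are less than $\delta$. Choose $m$ so that the sequences $r_x \res m$ for $x \in a_p$ are distinct. Write $i \sim j$ if $x_i$ and $x_j$ are in the same $\delta$-cone. To \emph{normalize} $Z$ is to keep only those $q$ such that $\delta_q > \gamma$ and for all $i, j < n$:
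\[
t_{x_i^q} \res \gamma = t_{x_i} \res \gamma, \qquad r_{x_i^q} \res m = r_{x_i} \res m, \qquad i \sim j \implies t_{x_i^q} \res \delta_q = t_{x_j^q} \res \delta_q.
\]
Suppose that $Z$ is normalized, $z \in \tilde Z$, $\delta_z = \delta$, and $z' \in \tilde Z \cap N$. We say that $z'$ \emph{branches off} $z$ if $t_{x_i^{z'}} \res \delta_{z'}$ and $t_{x_i^z} \res \delta$ are incomparable for all $i$. The points $x_i^{z'}$ and $x_i^z$ are \emph{twins}. The \emph{projection} is the map which fixes the points of $z$ and sends each $x_i^{z'}$ to its twin. The next lemma is immediate from the definitions.

\begin{lem} \label{shape}
Suppose that $z'$ branches off $z$. The following hold in $z \cup z'$.
\begin{enumerate}
\item A pair of points which are not twins has the same real meet and $<_R$-order as its projection. The real meet of two twins is not the real meet of any other pair.
\item A pair whose tree meet has height less than $\gamma$ has the same tree meet and $<_T$-order as its projection. Any other pair consists of tail points whose indices are in one $\sim$-class. The height of its tree meet is at least $\delta$ if both points are in $z$, is in $[\delta_{z'},\delta)$ if both are in $z'$, and is less than $\delta_{z'}$ otherwise. In the last case the meet, and the side on which the point of $z'$ lies, depend only on the class.
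\item If $\nu$ is a root level, then the projection preserves $\nu$-cones. If $\nu$ is a tail level of $z$ or $z'$, then each $\nu$-cone misses the root and meets at most one of the two tails. If $\nu$ is a tail level of $z'$, then the $\nu$-cones divide the tail of $z$ into its $\sim$-classes. \qed
\end{enumerate}
\end{lem}

The genericity of the points of a configuration is used through the following lemma.

\begin{lem} \label{product}
Let $(M,p,Z)$ be an amalgamation problem. Suppose that $\Theta \in N^+$ and $(x_0,\ldots,x_{n-1}) \in \Theta \subseteq \prod_{i<n} Q_i$, where $Q_i \subseteq X$. For each $i$, let $\Lcal_i$ be a countable collection of finite families of sets such that every positive subset of $Q_i$ meets all members of some family in $\Lcal_i$. Then there are $\Vcal_i \in \Lcal_i$, and for each $\vec V \in \prod_i \Vcal_i$ a tuple
\[
(y_0(\vec V),\ldots,y_{n-1}(\vec V)) \in \Theta \cap \textstyle\prod_i V_i,
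\]
such that $y_i(\vec V)$ depends only on $V_0,\ldots,V_i$.
\end{lem}

\begin{proof}
Call a set of $0$-tuples \emph{thick} if it is nonempty, and a set of $(j+1)$-tuples thick if its section at $y$ in the first coordinate is thick for a positive set of $y$. We claim that the section of $\Theta$ at $(x_0,\ldots,x_{j-1})$ is thick for each $j \le n$. This is clear for $j = n$. If it holds for $j+1$, then $x_j$ belongs to the set $A$ of all $y$ such that the section at $(x_0,\ldots,x_{j-1},y)$ is thick. If $j = 0$, then $A \in N^+$. Otherwise $A$ belongs to a model of $p$ separating $x_{j-1}$ from $x_j$. Either way $A$ is positive.

So $\Theta$ is thick, and we prove the conclusion for all thick sets by induction on $n$. For a positive set of $y$, the inductive hypothesis for the section at $y$ gives $\Vcal_1,\ldots,\Vcal_{n-1}$. These are the same for all $y$ in some positive set $A$. Choose $\Vcal_0 \in \Lcal_0$ all of whose members meet $A$, and pick a point of $A$ in each of them.
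\end{proof}

\section{A Zero-One Law for Trees} \label{tree section}

In this section we extract what we need from the theory of Aronszajn trees. We rely on two known results. The first is the Coloring Axiom for Trees. It follows for every Aronszajn tree from the conclusion of Theorem \ref{five}; see \cite[Section 4]{M}.

\begin{thm}[{\cite[Theorem 12.4]{KM}}] \label{CAT}
Assume $\BPFA$. If $W$ is an Aronszajn tree of sequences and $K \subseteq W$, then $W$ has an uncountable antichain whose pairwise meets are all in $K$ or all outside $K$.
\end{thm}

For a family $\Fcal$ of subtrees of an $\omega_1$-tree $U$, let $\Fcal^\perp$ consist of the subtrees having countable intersection with each member of $\Fcal$. The statement $\varphi(\Fcal)$ of \cite{KLMV} asserts that there are subtrees $W_\xi$ for $\xi < \omega_1$ and a club $D$ such that each $p \in U_\alpha$ with $\alpha \in D$ satisfies one of the following:
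\begin{enumerate}[(A)]
\item $p \in W_\xi \in \Fcal^\perp$ for some $\xi < \alpha$;
\item for all sufficiently large $\nu < \alpha$, if $\nu \in D$ then $p \res \nu \in W_\xi \in \Fcal$ for some $\xi < \nu$.
\end{enumerate}
For fixed $\Fcal$ it persists to $\omega_1$-preserving extensions. A forcing \emph{preserves subtrees} if each subtree in the extension of a ground model $\omega_1$-tree includes a ground model subtree.

\begin{thm}[{\cite[Corollary 5.2]{KM}}] \label{force phi}
For any family $\Fcal$ of subtrees of an $\omega_1$-tree, some proper forcing which preserves subtrees forces $\varphi(\Fcal)$.
\end{thm}

\begin{defn}
Let $C \subseteq \omega_1$ be a club. A \emph{tree over $T$} is a set $U = \bigcup_{\nu \in C} U_\nu$, closed under restriction to levels in $C$, where $U_\nu$ is a nonempty countable set of pairs $p = (\tau(p),g)$ with $\tau(p) \in T_\nu$ and $g$ a function on $\nu$. Nodes $p$ and $q$ are \emph{separated} if $\tau(p)$ and $\tau(q)$ are incomparable. A \emph{tree coloring} is a finite coloring $\Phi$ of the unordered separated pairs whose value does not change when the nodes are extended. A set is \emph{homogeneous} if its members are pairwise separated and all its pairs have the same color.
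\end{defn}

We regard $T$ itself as a tree over $T$. Since $T$ is special, every uncountable subset of $U$ has an uncountable pairwise separated subset.

\begin{lem} \label{homogeneous}
Assume $\BPFA$ and let $\Phi$ be a tree coloring of $U$. Every uncountable subset of $U$ has an uncountable homogeneous subset.
\end{lem}

\begin{proof}
We may assume that the set is $\{ u_x : x \in \omega_1 \}$, where the nodes are pairwise separated and $u_x$ has level at least $x$. View each node as a single sequence of pairs. Let $\Delta(x,y) = \Delta(u_x,u_y)$, and let $\sigma(x,y)$ be the least $\nu \in C$ such that $u_x \res \nu$ and $u_y \res \nu$ are separated. Thus $\Delta(x,y) < \sigma(x,y)$. Call a three element set \emph{sparse} if it can be listed as $x,x',y$ with $\sigma(x,y) \le \Delta(x,x')$.

Let $\p$ consist of the configurations $p$ on $\omega_1$ in which all triples are sparse and $\Delta(x,y) < \nu$ implies $\sigma(x,y) < \nu$, for all distinct $x,y \in a_p$ and all levels $\nu$ of $p$. Consider an amalgamation problem. Choose $\gamma < \delta$ above the root levels, the levels of $u_x$ for root points $x$, and all values of $\sigma$ on $a_p$ which are below $\delta$. Shrink $Z$, keeping $p$, so that for $q \in Z$:
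\begin{itemize}
\item $\delta_q > \gamma$, and $u_{x_i^q} \res \gamma$ does not depend on $q$;
\item tail nodes of $q$ which agree below $\gamma$ agree below $\delta_q$;
\item $\tau(u_{x_i^q}) \res \delta_q$ lies in an antichain of $T$ which depends only on $i$.
\end{itemize}
Take any $q \in Z \cap M$. A pair from $p \cup q$ with $\Delta < \gamma$ has the same values of $\Delta$ and $\sigma$ as its projection, so $\sigma < \gamma$. Any other pair with one point in each tail has $\gamma \le \Delta < \sigma < \delta_q$. The remaining pairs lie in one tail and have $\delta_q \le \Delta < \sigma < \delta$ or $\delta \le \Delta$. The requirement on levels follows. For a triple which lies in neither $p$ nor $q$, there are three cases. If all its pairs have $\Delta < \gamma$, it is sparse because its projection is. If exactly one pair has $\Delta \ge \gamma$, that pair serves as $x,x'$. If all its pairs have $\Delta \ge \gamma$, the two points in the same tail serve as $x,x'$. So $q$ is a solution.

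By Lemma \ref{proper} and $\BPFA$, there is an uncountable set $Y$ all of whose triples are sparse. Let $W$ be the Aronszajn tree of all initial segments of the $u_y$ for $y \in Y$. By sparseness, a node of $W$ has at most two immediate successors. Moreover, if $\Delta(x,y) < \Delta(x,x')$, then $u_x$ and $u_{x'}$ agree below $\sigma(x,y)$, and so $\Phi(u_x,u_y) = \Phi(u_{x'},u_y)$. Hence $\Phi(u_x,u_y)$ depends only on $u_x \meet u_y$. Finitely many applications of Theorem \ref{CAT} give an uncountable antichain of $W$ whose meets have one color. Extend each of its members to some $u_y$.
\end{proof}

\begin{lem}[Zero-One Law] \label{zero one}
Assume $\BPFA$ and let $\Phi$ be a tree coloring of $U$ with colors $i < k$. There are a club $E \subseteq C$, a function $\kappa : \bigcup_{\delta \in E} U_\delta \to k$, and sets $S_{i,\beta} \subseteq U$ for $i < k$ and $\beta < \omega_1$, such that:
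\begin{enumerate}
\item if $\delta \in E$ and $p \in U_\delta$, then for some $\beta < \delta$ we have $p \in S_{\kappa(p),\beta}$, and $\kappa(p \res \nu) = \kappa(p)$ for all $\nu \in E \cap (\beta,\delta)$;
\item every uncountable subset of $S_{i,\beta}$ has an uncountable homogeneous subset of color $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that a downwards closed set \emph{has color $i$} if all its separated pairs do, and let $\Fcal_i$ be the family of subtrees of color $i$. The downward closure of a homogeneous set of color $i$ has color $i$. So by Lemma \ref{homogeneous}, every subtree includes a member of some $\Fcal_i$.

Apply Theorem \ref{force phi} $k$ times to obtain a proper extension which preserves subtrees and satisfies $\varphi(\Fcal_i)$ for each of these ground model families. Let the sets $W^i_\xi$ and a common club $D$ be witnesses. We may assume that $D$ consists of fixed points of the enumeration of $C$, so that the indexing of levels is unambiguous. If $W^i_{\xi_i} \in \Fcal_i^\perp$ for all $i$, then $\bigcap_i W^i_{\xi_i}$ is countable, for otherwise it would include a ground model subtree and hence a member of some $\Fcal_i$. So after shrinking $D$, no node at a level in $D$ satisfies (A) for every $i$. Replace each $W^i_\xi$ which is not in $\Fcal_i$ by $\emptyset$, and put
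\[
S_{i,\beta} = \Big\{ q \in U : q \res \nu \in \bigcup_{\xi < \nu} W^i_\xi \text{ for all } \nu \in D \text{ strictly between $\beta$ and the level of $q$} \Big\}.
\]
Now each $W^i_\xi$ has color $i$, and each $p \in U_\alpha$ with $\alpha \in D$ lies in $S_{i,\beta}$ for some $i$ and some $\beta < \alpha$. The existence of $D$ and the $W^i_\xi$ with these two properties is a $\Sigma_1$-statement, so by $\BPFA$ such objects exist in $V$.

If $i \ne j$, then $W^i_\xi \cap W^j_\zeta$ has no separated pair and so is countable. Shrink $D$ so that this intersection misses $U_\nu$ whenever $\xi,\zeta < \nu \in D$, and let $E$ be the set of limit points of $D$. For $\delta \in E$ and $p \in U_\delta$, there is then a unique $i = \kappa(p)$ such that $p \in S_{i,\beta}$ for some $\beta < \delta$. Since $S_{i,\beta}$ is downwards closed, (1) holds.

For (2), by Lemma \ref{homogeneous} it is enough to show that any uncountable homogeneous $A \subseteq S_{i,\beta}$ has color $i$. The downward closure of $A$ meets $U_\nu \cap \bigcup_{\xi<\nu} W^i_\xi$ for each $\nu \in D$ above $\beta$. By pressing down, it has uncountable intersection with a single $W^i_\xi$. This intersection contains a separated pair, so the color of $A$ is $i$.
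\end{proof}

\begin{lem} \label{reflection}
For $l < n$, let $\Phi^l$ be a tree coloring of $U^l$, with $\kappa^l$ and the other objects as in Lemma \ref{zero one}. Let $N$ be a countable elementary submodel of $H(\omega_2)$ containing all of these. Suppose that $Z \in N$ is a subset of $\prod_l U^l$ in which each tuple lies on a single level, and that $(p_l)_l \in Z$ has level $\delta_N$. Then there is $(p'_l)_l \in Z \cap N$ such that for all $l$, the nodes $p'_l$ and $p_l$ are separated and $\Phi^l(p'_l,p_l) = \kappa^l(p_l)$. We may also prescribe whether $\tau(p_0')$ is to the left or to the right of $\tau(p_0)$.
\end{lem}

\begin{proof}
Let $i_l = \kappa^l(p_l)$. We may assume that the $l$-th coordinate of each member of $Z$ lies in a fixed set $S^l_{i_l,\beta_l} \in N$. Call two tuples of different levels \emph{linked} if their $l$-th coordinates are separated with color $i_l$ for all $l$, and the first node of the lower tuple lies on the prescribed side. Every uncountable subset of $Z$ contains a linked pair. Indeed, thin it out $n$ times using Lemma \ref{zero one}(2), and recall that the lexicographic order of $T$ contains neither $\omega_1$ nor $\omega_1^*$. Let $A \in N$ be a maximal subset of $Z$ with no linked pair. Then $A$ is countable, so $A \subseteq N$. By maximality, $(p_l)_l$ is linked to a member of $A$.
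\end{proof}

\section{Locally Constant Colorings} \label{local section}

We now make the first reduction, which also disposes of the well order. It rests on a lemma of $\textsf{ZFC}$.

\begin{lem} \label{ultrafilter}
Suppose that $c : X_0 \times X_0 \to 2$ has finite VC dimension and $X_0 \subseteq \omega_1$ is uncountable. There is an uncountable $X \subseteq X_0$ such that for every ultrafilter $\Ucal$ on $X$, the set $X$ is a countable union of sets $B$ with $\{ a \in X : R_a \text{ cuts } B \} \notin \Ucal$.
\end{lem}

\begin{proof}
Suppose not. We define uncountable sets $X_0 \supseteq X_1 \supseteq \cdots$. Given $X_k$, choose an ultrafilter $\Ucal_k$ on $X_k$ which witnesses failure, and let $\Jcal_k$ be the $\sigma$-ideal on $X_k$ generated by the sets $B$ such that $R_a$ does not cut $B$ for $\Ucal_k$-most $a$. It is proper and contains the countable sets. Choose distinct $b_\xi \in X_k$ for $\xi < \omega_1$ so that $b_\xi$ avoids each set in $\Jcal_k$ of the form $X_k \cap V$, where $V$ is a cell of finitely many of the rows $R_{b_\zeta}$ with $\zeta < \xi$. Let $X_{k+1} = \{ b_\xi : \xi < \omega_1 \}$. If a cell $V$ of finitely many rows of points of $X_{k+1}$ has uncountable intersection with $X_{k+1}$, then $X_k \cap V \notin \Jcal_k$.

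Fix $n$. By downward recursion on $k < n$, choose $a_k \in X_k$ so that all cells of $R_{a_k},\ldots,R_{a_{n-1}}$ have uncountable intersection with $X_k$. This is possible because for each cell $V$ of $R_{a_{k+1}},\ldots,R_{a_{n-1}}$ we have $X_k \cap V \notin \Jcal_k$, and so $R_a$ cuts $X_k \cap V$ for $\Ucal_k$-most $a$. We obtain $n$ rows with all cells nonempty. For large $n$ this is a contradiction.
\end{proof}

\begin{defn}
A coloring $c : X \times X \to 2$ is \emph{locally constant} if for every $u \in T$ and $i < 2$, the set $X_{u^\frown i} \times X_{u^\frown (1-i)}$ is a countable union of rectangles on which $c$ is constant.
\end{defn}

\begin{prop} \label{locally constant}
Assume $\BPFA$, and let $c$ and $X_0$ be as in Lemma \ref{ultrafilter}. There are an uncountable $Y \subseteq X_0$ and a locally constant $c^+ : Y \times Y \to 2$ of finite VC dimension such that $c^+(x,y) = c(x,y)$ for all $x < y$ in $Y$.
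\end{prop}

\begin{proof}
Fix $X$ as in Lemma \ref{ultrafilter}. Say that $B \subseteq X$ \emph{settles} the ordered pair $(x,y)$ if $y \in B$ and $R_x$ does not cut $B$. Let $\p$ consist of the configurations $p$ on $X$ such that whenever $N' \in \Ncal_p$ and $x,y \in a_p \setminus N'$ lie in different $\delta_{N'}$-cones, some $B \in N'$ settles $(x,y)$.

Consider a normalized amalgamation problem. For each root model, and each pair $(x_i,x_j)$ for which it is required to contain a settling set, fix such a set. Shrink $Z$ so that this set settles $(x_i^q,x_j^q)$ for all $q \in Z$. It then settles $(x_i^q,x_j)$ and $(x_i,x_j^q)$ too. This takes care of the root models in $p \cup q$.

Call $Z' \subseteq Z$ \emph{large} if every member of $H(\omega_2)$ belongs to $N_q$ for some $q \in Z'$. The sets which are not large form a $\sigma$-ideal. The set $Z$ is large, since otherwise a witness would lie in $N = N_p$. Suppose that $Z' \in M$ is large and $i,j < n$. Call $B \subseteq X$ \emph{heavy} if $\{ q \in Z' : x_i^q \in B \}$ is large. We refine $Z'$ in two ways.

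First, take an ultrafilter in $M$ which consists of heavy sets, and a cover in $M$ as in Lemma \ref{ultrafilter}. If $B$ is a member of the cover containing $x_j$, then $B \in N$, and the set of $q \in Z'$ such that $R_{x_i^q}$ does not cut $B$ is large and belongs to $M$. For these $q$, the set $B$ settles $(x_i^q,x_j)$.

Second, we claim that there are finitely many heavy sets such that no $R_a$ with $a \in X$ cuts all of them. Otherwise some ultrafilter on $X$ contains $\{ a \in X : R_a \text{ cuts } B \}$ for every heavy $B$. This contradicts Lemma \ref{ultrafilter}, since every countable cover of $X$ has a heavy member. By elementarity, there is therefore a heavy $B' \in N$ which $R_{x_j}$ does not cut. The set of $q \in Z'$ with $x_i^q \in B'$ is large and belongs to $M$, and for these $q$, the set $B'$ settles $(x_j,x_i^q)$.

Perform these refinements one after another for all $i$ and $j$. Choose $q \in M$ in the resulting large set so that $N_q$ contains all the sets $B$ and $B'$ used, as well as settling sets for all $(x_i,x_j)$ with $i \not\sim j$. Then the requirement holds in $p \cup q$ for the tail models of $q$. It holds for the tail models of $p$ because they contain $a_q$. So $q$ is a solution.

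Work in a generic extension in which the union $Y_0$ of the sets $a_p$ is uncountable, and let $\Ncal$ be the union of the chains $\Ncal_p$. For $y \in Y_0$, let $M_y$ be the union of the models in $\Ncal$ which omit $y$, and let $\delta_y = M_y \cap \omega_1$. If $x < y$ are in $Y_0$, then $x < \delta_y \le y$. Since $T$ is special, there is an uncountable $Y \subseteq Y_0$ on which the nodes $t_y \res \delta_y$ are pairwise incomparable.

Let $x \ne y$ be in $Y$ with tree meet $u$. The least model $N_u \in \Ncal$ whose level exceeds $\Ht(u)$ omits both $x$ and $y$. So some $B \in N_u \subseteq M_y$ settles $(x,y)$. Let $c^+(x,y)$ be the value which $c(x,\cdot)$ takes at all but countably many points of $B$. Any finitely many subsets of $X$ in $M_y$ which contain $y$ have uncountable intersection, so this value does not depend on $B$. As $N_u$ is countable, $c^+$ is locally constant. If $x < y$, then the countable set of exceptions lies in a model omitting $y$, and hence $c^+(x,y) = c(x,y)$. Put $c^+(x,x) = 0$.

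If $A \subseteq Y$ is finite and $y \in Y \setminus A$, then by intersecting settling sets we find $y^*$ with $c(x,y^*) = c^+(x,y)$ for all $x \in A$. So the columns of $c^+$ induce at most $|A|$ more subsets of $A$ than those of $c$. By the Sauer--Shelah lemma, $c^+$ has finite VC dimension. The conclusion of the proposition is a $\Sigma_1$-statement, so it holds in $V$.
\end{proof}

\section{Grids and Samples} \label{regularity section}

In this section we develop the regularity theory, which requires no forcing axiom. For this section and the next, fix an uncountable $X \subseteq \omega_1$ and a locally constant $c : X \times X \to 2$ of finite VC dimension.

Let $\Gcal_\nu$ be the family of rows and columns of points of $X \cap \nu$. Write $\dim_\nu(B) \le j$ if there are no $j+1$ members of $\Gcal_\nu$ all of whose cells meet $B$. Thus $\dim_\nu(B) \le -1$ means that $B$ is empty. Let $e$ be the least integer such that for every $\nu < \omega_1$, the set $X$ is a countable union of sets $B$ with $\dim_\nu(B) \le e$. Fix $\nu_0$ such that $X$ is not a countable union of sets $B$ with $\dim_{\nu_0}(B) \le e-1$. Let $\Jcal$ be the $\sigma$-ideal generated by the latter sets and the singletons. It is proper: if $e > 0$ the singletons add nothing, and if $e = 0$ it is the ideal of countable sets.

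Let $C$ be a club of ordinals above $\nu_0$, each of which is the level of a model. For $\nu \in C$, the $\nu$-cones partition $X \setminus \nu$. Refine this partition to a countable partition into sets $Q$ with $\dim_\nu(Q) \le e$, which we call \emph{$\nu$-pieces}. A set $G$ is \emph{$\nu$-tame on $B$} if on each finite subset of $B$ it agrees with some member of $\Gcal_\nu$.

\begin{lem} \label{tame}
If $\nu \in C$, $t \in T_\nu$, and $a \in X \setminus X_t$, then the row and the column of $a$ are $\nu$-tame on $X_t$.
\end{lem}

\begin{proof}
This is trivial if $a < \nu$. Otherwise let $N$ be a model of level $\nu$. Since $t_a \meet t \in N$, each pair $(a,y)$ with $y \in X_t$ lies in a rectangle $A_y \times B_y \in N$ on which $c$ is constant. Finitely many of the sets $A_y$ have nonempty intersection, and so have a common point $a' < \nu$. The rows of $a$ and $a'$ agree at the corresponding points $y$. Columns are treated in the same way.
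\end{proof}

\begin{defn}
The only \emph{grid of depth $0$} is $\{X\}$. A \emph{grid of depth $h+1$} is obtained from a grid of depth $h$ by dividing each member $V$ into $2^e$ parts, using the cells of $e$ members of $\Gcal_{\nu_0}$ which may depend on $V$. A set $B$ \emph{fills} a grid $\Vcal$ if $B \cap V$ is positive for all $V \in \Vcal$. A \emph{sample} for $(B,\Vcal)$ is a subset of $B$ with exactly one point in each $V \in \Vcal$.
\end{defn}

A grid of depth $h$ is counted as an indexed family of $2^{eh}$ sets. There are countably many grids. For $h \ge 1$, put $\varepsilon_h = (1-2^{-e})^h$ and $\eta_h = \varepsilon_h + 2^{-h}$.

\begin{lem} \label{grids}
\begin{enumerate}
\item Every positive set fills a grid of each depth. Any grid which it fills can be refined to one of the next depth which it fills.
\item Suppose that $\nu \ge \nu_0$, $\dim_\nu(Q) \le e$, $G$ is $\nu$-tame on $Q$, and $\Vcal$ is a grid of depth $h$. Then $G$ splits $Q \cap V$ for at most a fraction $\varepsilon_h$ of the $V \in \Vcal$.
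\end{enumerate}
\end{lem}

\begin{proof}
(1) It is enough to show that a positive set $B$ fills a grid of depth $1$. Remove from $B$ all null sets of the form $B \cap V$, where $V$ is a cell of $e$ members of $\Gcal_{\nu_0}$. What remains is positive, so it meets all cells of some $e$ members of $\Gcal_{\nu_0}$. These cells have positive intersection with $B$.

(2) When a set is divided into $2^e$ parts $V$, the set $G$ cannot split all the sets $Q \cap V$. If it did, some member of $\Gcal_\nu$ would do the same, contradicting $\dim_\nu(Q) \le e$. Since subsets of an unsplit set are unsplit, the bound follows by induction.
\end{proof}

For nonempty finite sets $\mu$ and $\lambda$, let $\mu(G) = |\mu \cap G|/|\mu|$, and let $b(\mu,\lambda)$ be the average of a function $b$ over $\mu \times \lambda$. The next lemma says that it hardly matters how points are chosen from grids.

\begin{lem} \label{sampling}
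Let $Q$ be a $\nu$-piece and $Q'$ a $\nu'$-piece. Suppose that $b : Q \times Q' \to 2$ has columns which are $\nu$-tame on $Q$ and rows which are $\nu'$-tame on $Q'$. Let $\Vcal$ and $\Wcal$ be grids of depth $h$, and let $\mu$ and $\lambda$ be samples for $(Q,\Vcal)$ and $(Q',\Wcal)$. On a finite probability space, let $V \in \Vcal$ and $W \in \Wcal$ be independent and uniformly distributed, and let $v \in Q \cap V$ and $w \in Q' \cap W$ be random points. If $v$ is independent of $W$, or $w$ is independent of $V$, then the expectation of $b(v,w)$ is within $2\eta_h$ of $b(\mu,\lambda)$.
\end{lem}

\begin{proof}
By symmetry assume that $v$ is independent of $W$. Let $v^*$ and $w^*$ be the points of $\mu \cap V$ and $\lambda \cap W$. By Lemma \ref{grids}(2), the row of $v$ splits $Q' \cap W$ with probability at most $\eta_h$. Outside this event, $b(v,w) = b(v,w^*)$. Since $w^*$ is independent of $V$, in the same way $b(v,w^*) = b(v^*,w^*)$ outside an event of probability at most $\eta_h$. The expectation of $b(v^*,w^*)$ is $b(\mu,\lambda)$.
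\end{proof}

For a nonempty finite $\mu \subseteq X$, define its \emph{average type} $f_\mu : \omega_1 \to [0,1]^2$ as follows. If $a \in X$ has row $G$ and column $G'$, then $f_\mu(a) = (\mu(G),\mu(G'))$. Otherwise $f_\mu(a) = (0,0)$. Let $\| \cdot \|_\nu$ be the supremum norm taken over all $a < \nu$ and both coordinates.

\begin{lem}[Approximation Lemma] \label{approximation}
There are countable sets $S_\nu$ of functions from $\nu$ to $[0,1]^2$, for $\nu < \omega_1$, whose union is closed under restriction and which satisfy the following. If a $\nu$-piece $Q$ fills a grid $\Vcal$ of depth $h$, and $\mu$ is a sample for $(Q,\Vcal)$, then $\| f_\mu - f \|_\nu \le \eta_h$ for some $f \in S_\nu$.
\end{lem}

\begin{proof}
Let $\nu \ge \nu_0$. Suppose that $\dim_\nu(Q) \le e$ and that $Q$ fills each grid in a refining sequence $(\Vcal_j)$, where $\Vcal_j$ has depth $j$. Let $\mu_j$ be a sample for $(Q,\Vcal_j)$. By Lemma \ref{grids}(2), $\| f_{\mu_j} - f_{\mu_l} \|_\nu \le \varepsilon_j$ for $j \le l$. So the functions $f_{\mu_j} \res \nu$ have a uniform limit, which is within $\varepsilon_j$ of the $j$-th term. Let $L_\nu$ be the set of all limits obtained in this way. For $\nu < \nu_0$, let $L_\nu$ consist of the restrictions of members of $L_{\nu_0}$. The union of the sets $L_\nu$ is closed under restriction.

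We claim that $L_\nu$ is separable in $\| \cdot \|_\nu$. We may assume that $\nu \ge \nu_0$. Fix $j$ and a countable cover of $X$ by sets $P$ with $\dim_\nu(P) \le e$. Let $f \in L_\nu$ arise from $Q$, $(\Vcal_l)$, and $(\mu_l)$. For each $V \in \Vcal_j$, choose a member $P_V$ of the cover and a grid $\Wcal_V$ of depth $1$ which is filled by $Q \cap V \cap P_V$. There are countably many possibilities for the data $(\Vcal_j, (P_V,\Wcal_V)_{V \in \Vcal_j})$. Suppose that $f'$, arising from $Q'$ and samples $\mu'_l$, has the same data. Let $G \in \Gcal_\nu$ split neither $Q \cap V$ nor $Q' \cap V$. Then $G$ includes both of these sets or is disjoint from both. Otherwise $G$ would split $P_V \cap W$ for every $W \in \Wcal_V$, contradicting $\dim_\nu(P_V) \le e$. Hence $\| f_{\mu_j} - f_{\mu'_j} \|_\nu \le 2\varepsilon_j$, and $\| f - f' \|_\nu \le 4\varepsilon_j$. This proves the claim.

We now construct countable sets $S_\nu$ so that $L_\nu$ lies in the uniform closure of $S_\nu$. We maintain closure under restriction and under \emph{splicing}: if $\xi < \nu$, $g' \in S_\xi$, and $g \in S_\nu$, then $g' \cup (g \res [\xi,\nu)) \in S_\nu$. Start with the empty function, and at successor stages take all extensions by a pair of rationals. If $\nu$ is a limit, fix an increasing sequence $0 = \xi_0 < \xi_1 < \cdots$ cofinal in $\nu$. For each $f$ in a countable dense subset of $L_\nu$ and each rational $\epsilon > 0$, choose $g_l \in S_{\xi_{l+1}}$ within $\epsilon$ of $f \res \xi_{l+1}$, and put
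\[
g = \bigcup_{l} \big( g_l \res [\xi_l,\xi_{l+1}) \big)
\]
into $S_\nu$. Then $\| f - g \|_\nu \le \epsilon$, and the proper restrictions of $g$ are already present by splicing. Close $S_\nu$ under splicing. This keeps it countable and creates no new proper restrictions.

Finally, by Lemma \ref{grids}(1), a sample $\mu$ as in the statement has $f_\mu \res \nu$ within $\varepsilon_h$ of a member of $L_\nu$. Since $\varepsilon_h < \eta_h$, we are done.
\end{proof}

\section{Reduction to the Two Meets} \label{meet section}

In this section we assume $\BPFA$ and show that on an uncountable set, $c$ is a function of the tree meet and the real meet. We begin by transferring the averages of $c$ to a tree.

Let $h \ge 1$, $\nu \in C$, $t \in T_\nu$, and $f,g \in S_\nu$. A pair $(\mu,\lambda)$ of nonempty finite subsets of $X_t$ \emph{$h$-fits} $(t,f,g)$ if $\| f_\mu - f \|_\nu \le \eta_h$ and $\| f_\lambda - g \|_\nu \le \eta_h$. Such a pair also $h$-fits the restrictions of $(t,f,g)$ to levels in $C$. The triples which are $h$-fitted by some pair therefore form a tree $U^h$ over $T$. Its levels are nonempty by Lemma \ref{approximation}.

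\begin{lem} \label{Phi}
There is a tree coloring $\Phi^h$ of $U^h$, with values in a finite subset of $[0,1]$, such that
\[
| c(\mu,\lambda') - \Phi^h(p,p') | \le 5\eta_h
\]
whenever $\tau(p)$ is to the left of $\tau(p')$, $(\mu,\lambda)$ $h$-fits $p$, and $(\mu',\lambda')$ $h$-fits $p'$.
\end{lem}

\begin{proof}
Choose a pair $(\mu_q,\lambda_q)$ which $h$-fits $q$, for each $q \in U^h$. Given $p$ and $p'$ as above, let $\nu \in C$ be least such that $q = p \res \nu$ and $q' = p' \res \nu$ are separated. Let $\Phi^h(p,p')$ be $c(\mu_q,\lambda_{q'})$, rounded down to a multiple of $\eta_h$. This is a tree coloring. By Lemma \ref{tame}, the column of each point of $\lambda'$ agrees on $\mu \cup \mu_q$ with a member of $\Gcal_\nu$. Since $\| f_\mu - f_{\mu_q} \|_\nu \le 2\eta_h$, we get $| c(\mu,\lambda') - c(\mu_q,\lambda') | \le 2\eta_h$. Similarly, $| c(\mu_q,\lambda') - c(\mu_q,\lambda_{q'}) | \le 2\eta_h$.
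\end{proof}

Apply Lemma \ref{zero one} to each $\Phi^h$ to obtain $\kappa^h$. Let $E$ be a club of levels of models which contain all of these objects. The next lemma defines, for two points of a cone, the color which one of them is expected to form with a copy of the other.

\begin{lem} \label{limit coloring}
For each $\delta \in E$ there is a $2$-valued function $d_\delta$, defined on the pairs of points lying in a common $\delta$-cone, such that:
\begin{enumerate}
\item on each $\delta$-cone, the rows and columns of $d_\delta$ are $\delta$-tame;
\item $| d_\delta(\mu,\lambda) - \kappa^h(p) | \le 5\eta_h$ whenever $(\mu,\lambda)$ $h$-fits $p \in U^h_\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $t \in T_\delta$ and a model $N$ of level $\delta$. By compactness, it is enough to define $d_\delta$ on $A \times A$ for a finite $A \subseteq X_t$, so as to satisfy (1) on $A$ and finitely many instances $(h_l,p_l,\mu_l,\lambda_l)$ of (2) with $\mu_l,\lambda_l \subseteq A$.

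Let $Z$ be the set of tuples $(t',(p'_l)_l)$, of some level $\nu \in C$ and with $\tau(p'_l) = t'$, for which there is a bijection $x \mapsto x'$ of $A$ onto a set $A' \subseteq X_{t'}$ such that:
\begin{itemize}
\item the image $(\mu'_l,\lambda'_l)$ of $(\mu_l,\lambda_l)$ $h_l$-fits $p'_l$;
\item the image of $\{ G \cap A : G \in \Gcal_\delta \}$ is $\{ G \cap A' : G \in \Gcal_\nu \}$.
\end{itemize}
Only a finite pattern is needed to define $Z$, so $Z \in N$. Also $(t,(p_l)_l) \in Z$. Apply Lemma \ref{reflection}, with a constant coloring of $T$ in the first coordinate, to get a tuple in $Z \cap N$ with $t'$ to the left of $t$ and $\Phi^{h_l}(p'_l,p_l) = \kappa^{h_l}(p_l)$ for all $l$. Put $d_\delta(x,y) = c(x',y)$.

The instances of (2) follow from Lemma \ref{Phi}. The rows are $\delta$-tame since $x' < \delta$. By Lemma \ref{tame}, the column of $y \in A$ agrees on $A'$ with a member of $\Gcal_\nu$, and so its preimage agrees on $A$ with a member of $\Gcal_\delta$.
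\end{proof}

\begin{prop} \label{two meets}
There is an uncountable $Y \subseteq X$ such that for $x \prec y$ in $Y$, the value $c(x,y)$ depends only on $t_x \meet t_y$ and $r_x \meet r_y$.
\end{prop}

\begin{proof}
Use the ideal $\Jcal$ of Section \ref{regularity section}, and require models to contain $E$ and $(d_\nu : \nu \in E)$. Let $\p$ consist of the configurations whose trace $(a,F)$ satisfies:
\begin{enumerate}[(P1)]
\item for $x \prec y$ in $a$, the value $c(x,y)$ depends only on $t_x \meet t_y$ and $r_x \meet r_y$;
\item for each $\nu \in F$ and $t \in T_\nu$, and for $x <_R y$ in $a \cap X_t$, the value $d_\nu(x,y)$ depends only on $r_x \meet r_y$.
\end{enumerate}
By Lemma \ref{proper} and $\BPFA$, it suffices to solve a normalized amalgamation problem $(M,p,Z)$.

For $i \sim j$, let $b_{ij} = d_\delta(x_i,x_j)$. Shrink $Z$, keeping $p$, so that for all $q \in Z$:
\begin{itemize}
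\item the increasing bijection from $a_p$ to $a_q$ preserves $c$, and preserves $d_\nu$ and membership in each $\nu$-piece for every root level $\nu$;
\item $d_{\delta_q}(x_i^q,x_j^q) = b_{ij}$ for $i \sim j$;
\item for $i \not\sim j$, the pair $(x_i^q,x_j^q)$ lies in a fixed rectangle from $N$ on which $c$ is constant.
\end{itemize}
Let $z \in \tilde Z$ have $\delta_z = \delta$ and tail points $y_i$, and let $z' \in \tilde Z \cap N$ have tail points $y'_i$. Say that $z'$ \emph{matches} $z$ if it branches off $z$ and for all $i \ne j$:
\begin{enumerate}[(a)]
\item if $i \sim j$, then $c(y'_i,y_j) = b_{ij}$ in case $y'_i <_T y_i$, and $c(y_i,y'_j) = b_{ij}$ in case $y_i <_T y'_i$;
\item if $i \sim j$, then $d_\nu(y_i,y_j) = b_{ij}$ for each tail level $\nu$ of $z'$;
\item if $\nu$ is a root level and $x_i,x_j$ share a $\nu$-cone, then $d_\nu(y'_i,y_j) = d_\nu(y_i,y'_j) = d_\nu(x_i,x_j)$.
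\end{enumerate}

We check with Lemma \ref{shape} that $z \cup z'$ then satisfies (P1) and (P2). Twins can be ignored, since no other pair has the same real meet. A pair whose tree meet has height less than $\gamma$ has the same color as its projection. For the other pairs with one point in each tail, (P1) follows from (a) together with (P2) for $z$ at level $\delta$. A tree meet of any remaining pair is shared only by pairs from the same tail. This gives (P1). At root levels, (P2) follows from (c). At tail levels of $z'$ it follows from (b), and at tail levels of $z$ nothing has changed.

So it is enough to match the trace of $p$. Suppose that this is impossible. Let $Q_i$ be the $\delta$-piece containing $x_i$. Let $\Theta$ be the set of tuples in $\prod_i Q_i$ which are the tail points of some $z \in \tilde Z$ with $\delta_z = \delta$ matched by no member of $\tilde Z \cap N$. Then $\Theta \in N^+$ and $(x_i)_i \in \Theta$. Let $\ell = |\Ncal_p|$, and choose $h$ so that $\eta = \eta_h$ satisfies $28 n^2 \ell \eta < 1$.

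Apply Lemma \ref{product}, with $\Lcal_i$ the set of grids of depth $h$ filled by $Q_i$. Its hypothesis holds by Lemma \ref{grids}(1). We obtain grids $\Vcal_i$ and, for $\vec V \in \prod_i \Vcal_i$, unmatched traces $z(\vec V)$ with tail points $y_i(\vec V) \in Q_i \cap V_i$ depending only on $V_0,\ldots,V_i$. Choose a sample $\mu_i$ for $(Q_i,\Vcal_i)$. By Lemma \ref{approximation}, for all $i \sim j$, including $i = j$, the pair $(\mu_i,\mu_j)$ $h$-fits some $p_{ij} \in U^h_\delta$. Choose $\beta < \delta$ so that $\kappa^h(p_{ij} \res \nu) = \kappa^h(p_{ij})$ for all $i \sim j$ and $\nu \in E \cap (\beta,\delta)$.

The grids and $\tilde Z$ belong to $N$. So we can apply Lemma \ref{reflection} to the set of all tuples $(p'_{ij})_{i \sim j}$ from $U^h$, of some level $\delta' > \beta$, for which there exist:
\begin{itemize}
\item $\delta'$-pieces $Q'_i$ and samples $\mu'_i$ for $(Q'_i,\Vcal_i)$ such that $(\mu'_i,\mu'_j)$ $h$-fits $p'_{ij}$;
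\item for each $\vec V \in \prod_i \Vcal_i$, a trace $z'(\vec V) \in \tilde Z$ with first tail level $\delta'$ and tail points $y'_i(\vec V) \in Q'_i \cap V_i$.
\end{itemize}
We obtain such objects in $N$, with $p'_{ij}$ and $p_{ij}$ separated and $\Phi^h(p'_{ij},p_{ij}) = \kappa^h(p_{ij})$. In particular, every $z'(\vec V')$ branches off every $z(\vec V)$.

Now choose $\vec V$ and $\vec V'$ independently and uniformly at random, and write $y_i = y_i(\vec V)$ and $y'_i = y'_i(\vec V')$. We show that $z'(\vec V')$ matches $z(\vec V)$ with positive probability. Fix $i \ne j$. Note that $y_i$ is independent of $V_j$ if $i < j$, and $y_j$ is independent of $V_i$ if $j < i$. If $i \sim j$, then $d_\delta(y_i,y_j)$ is always $b_{ij}$, so Lemmas \ref{sampling} and \ref{limit coloring} give
\begin{equation} \label{seven}
| \kappa^h(p_{ij}) - b_{ij} | \le 7\eta.
\end{equation}

For (a), suppose that $\tau(p'_{ij})$ is to the left of $\tau(p_{ij})$. By Lemma \ref{tame}, we can apply Lemma \ref{sampling} to $c$ on $Q'_i \times Q_j$. So the expectation of $c(y'_i,y_j)$ is within $2\eta$ of $c(\mu'_i,\mu_j)$, which by Lemma \ref{Phi} is within $5\eta$ of $\kappa^h(p_{ij})$. Since $b_{ij} \in \{0,1\}$, it follows from \eqref{seven} that $c(y'_i,y_j) \ne b_{ij}$ with probability at most $14\eta$. In the other case, argue in the same way on $Q_i \times Q'_j$.

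For (b), condition on $\vec V'$ and let $\nu$ be a tail level of $z'(\vec V')$. Then $\nu \in E \cap (\beta,\delta)$. The rows and columns of $d_\nu$ on $Q_i \times Q_j$ are $\nu$-tame and hence $\delta$-tame. So the expectation of $d_\nu(y_i,y_j)$ is within $2\eta$ of $d_\nu(\mu_i,\mu_j)$. The latter is within $5\eta$ of $\kappa^h(p_{ij} \res \nu) = \kappa^h(p_{ij})$. Again the probability of failure is at most $14\eta$.

For (c), let $P_i$ and $P_j$ be the $\nu$-pieces of $x_i$ and $x_j$. They contain $y_i,y'_i$ and $y_j,y'_j$ respectively, so there are samples for $(P_i,\Vcal_i)$ and $(P_j,\Vcal_j)$. By Lemma \ref{sampling}, the expectations of $d_\nu(y_i,y_j)$, $d_\nu(y'_i,y_j)$, and $d_\nu(y_i,y'_j)$ are all within $2\eta$ of the same number. The first of these variables is always $d_\nu(x_i,x_j)$. So each of the other two differs from this value with probability at most $4\eta$.

There are at most $2n^2\ell$ equations in (a), (b), and (c), and each fails with probability at most $14\eta$. By the choice of $h$, some $z'(\vec V')$ matches some $z(\vec V)$. This contradicts the definition of $\Theta$.
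\end{proof}

\section{Eliminating the Meets} \label{elimination section}

For each fixed real meet, Theorem \ref{CAT} can remove the dependence on the tree meet. The difficulty is to do this for infinitely many real meets at once, and here finite VC dimension is needed one more time.

Assume $\BPFA$. Fix an uncountable $X \subseteq \omega_1$, a coloring $c : X \times X \to 2$ of finite VC dimension, and a function $H : T \times {}^{<\omega}2 \to 2$ such that
\[
c(x,y) = H(t_x \meet t_y, r_x \meet r_y) \quad \text{for all } x \prec y \text{ in } X.
\]
For each $s \in {}^{<\omega}2$, the map $(t,t') \mapsto H(t \meet t',s)$ is a tree coloring of $T$. Let $\kappa(\cdot,s)$ be given by Lemma \ref{zero one}. Let $E$ be a club of levels of models containing all of these objects.

\begin{defn}
Let $F \subseteq E$ be finite and nonempty, and let $t \in T_{\max F}$. A sequence $s$ is \emph{$(t,F)$-steady} if $\kappa(t \res \nu,s)$ is the same for all $\nu \in F$. A set $A$ is \emph{$F$-unsteady} if for some $t \in T_{\max F}$ we have $A \subseteq X_t$ and no real meet of two points of $A$ is $(t,F)$-steady. For a club $D \subseteq E$, let $\Jcal_D$ be the $\sigma$-ideal on $X$ generated by the singletons and the $F$-unsteady sets with $F \subseteq D$.
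\end{defn}

\begin{lem} \label{steady}
There is a club $D \subseteq E$ such that $X \notin \Jcal_D$.
\end{lem}

\begin{proof}
Suppose not. Define clubs $E = D_0 \supseteq D_1 \supseteq \cdots$ as follows. For each $\beta < \omega_1$, choose a countable family $\Acal_{j,\beta}$ covering all but countably many points of $X$, and for each of its members a set $F \subseteq D_j \setminus (\beta+1)$ for which that member is $F$-unsteady. Let $D_{j+1}$ consist of those $\delta \in D_j$ which are above all the sets $F$ chosen for $\beta < \delta$.

Fix $n \ge 1$ and $\delta^* \in D_n$. Let $\Acal$ consist of the $\delta^*$-cones and the members of $\Acal_{j,\beta}$ for $j < n$ and $\beta < \delta^*$. Choose $x \in X \setminus \delta^*$ which is covered by each of these families $\Acal_{j,\beta}$, and which lies in no countable set obtained by intersecting finitely many members of $\Acal$. Let $\Ucal$ be an ultrafilter on $X \setminus \{x\}$ containing $A \setminus \{x\}$ whenever $x \in A \in \Acal$. For $\nu \in E$ with $\nu \le \delta^*$, write
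\[
k(\nu,y) = \kappa(t_x \res \nu, r_x \meet r_y), \qquad k(\nu) = \lim_{y \to \Ucal} k(\nu,y).
\]
If $x \in A \in \Acal$ and $A$ is $F$-unsteady, then $k(\cdot)$ is not constant on $F$. Consequently:
\begin{itemize}
\item[$(*)$] if $j < n$, $\delta \in D_{j+1}$, and $\beta < \delta \le \delta^*$, then $k(\cdot)$ takes both values on $D_j \cap (\beta,\delta)$.
\end{itemize}

Choose $B \in \Ucal$ which is contained in the $\delta^*$-cone of $x$ and lies on one side of $x$ in $<_R$. By recursion on $l \le n$ we find $y_0,\ldots,y_{l-1} \in B$, and ordinals $\delta_{\sigma,l} \in D_{n-l}$ for $\sigma \in {}^n 2$, such that $k(\delta_{\sigma,l},y_i) = \sigma(i)$ for $i < l$. Start with $\delta_{\sigma,0} = \delta^*$. By $(*)$ and Lemma \ref{zero one}(1), there is $\delta_{\sigma,l+1} \in D_{n-l-1}$ below $\delta_{\sigma,l}$ with $k(\delta_{\sigma,l+1}) = \sigma(l)$ at which the values $k(\cdot,y_i)$ for $i < l$ are unchanged. Then $\Ucal$-most points of $B$ serve as $y_l$ for all $\sigma$ simultaneously.

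Let $s_i = r_x \meet r_{y_i}$, and let $m$ exceed the lengths of the $s_i$. Fix $\sigma$ and put $t = t_x \res \delta_{\sigma,n}$. Apply Lemma \ref{reflection} to the nodes $t'$ for which some $x' \in X_{t'}$ has $r_{x'} \res m = r_x \res m$. We obtain such $t'$ and $x'$, with $t'$ on either prescribed side of $t$, and with $H(t' \meet t,s_i) = \sigma(i)$ for all $i < n$. The two meets of $x'$ and $y_i$ are $t' \meet t$ and $s_i$. If $B$ is $<_R$-above $x$, take $t'$ on the left; then $x' \prec y_i$ and $c(x',y_i) = \sigma(i)$. Otherwise take $t'$ on the right; then $c(y_i,x') = \sigma(i)$. So $c$ or its transpose shatters a set of size $n$. For large $n$ this is a contradiction.
\end{proof}

\begin{prop} \label{constant}
There is an uncountable $Y \subseteq X$ such that $c$ is constant on the pairs $x \prec y$ from $Y$.
\end{prop}

\begin{proof}
Use the ideal $\Jcal_D$ of Lemma \ref{steady}, and require models to contain $D$. Call a trace $(a,F)$ \emph{good} if there is a function $g$ on its set of real meets such that for distinct $x,y \in a$ with real meet $s$:
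\begin{itemize}
\item $H(t_x \meet t_y,s) = g(s)$;
\item $\kappa(t,s) = g(s)$ whenever $\nu \in F$, $t \in T_\nu$, and $x,y \in X_t$.
\end{itemize}
Let $\p$ consist of the configurations with good traces. Consider a normalized amalgamation problem. All members of $Z$ have the same set $\Sigma$ of real meets, and we may assume that they have the same function $g$. Let $u_i = t_{x_i} \res \delta$, and let $F$ consist of the root levels and $\delta$.

Suppose that there is no solution. Let $\Theta \in N^+$ be the set of tuples in $\prod_i X_{u_i}$ which are the tail points of some $z \in \tilde Z$ with $\delta_z = \delta$ such that $z \cup z'$ is good for no $z' \in \tilde Z \cap N$. Every positive subset of $X_{u_i}$ has a $(u_i,F)$-steady real meet $s$, and so meets both $\{ y : s^\frown 0 \subseteq r_y \}$ and $\{ y : s^\frown 1 \subseteq r_y \}$. Apply Lemma \ref{product} to these two element families. We obtain $(u_i,F)$-steady sequences $s_i$ and traces $z^0$ and $z^1$, witnessing membership in $\Theta$, such that the real of the $i$-th tail point of $z^\epsilon$ extends $s_i{}^\frown \epsilon$. Let $\Sigma' = \Sigma \cup \{ s_i : i < n \}$. Choose $\beta < \delta$ so that $\kappa(u_i \res \nu,s) = \kappa(u_i,s)$ for all $i$, all $s \in \Sigma'$, and all $\nu \in E \cap (\beta,\delta)$.

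Reflect $z^0$ using Lemma \ref{reflection}. This gives $z' \in \tilde Z \cap N$ with $\delta_{z'} > \beta$ which branches off $z^1$, and whose tail points $y'_i$ satisfy $s_i{}^\frown 0 \subseteq r_{y'_i}$ and
\[
H(t_{y'_i} \meet u_i, s) = \kappa(u_i,s) \quad \text{for all } s \in \Sigma'.
\]
The real meet of the $i$-th pair of twins in $z^1 \cup z'$ is $s_i$. Extend $g$ by $g(s_i) = \kappa(u_i,s_i)$. We verify with Lemma \ref{shape} that this function shows $z^1 \cup z'$ to be good.

For twins, the first requirement is the displayed equation and the second is the steadiness of $s_i$. Consider another pair with one point in each tail, with indices $i$ and $j$ and real meet $s$. The second requirement concerns only root levels and is inherited from the projection. The first is also inherited if $i \not\sim j$. If $i \sim j$, it follows from the displayed equation, since $\kappa(u_i,s) = g(s)$ by the goodness of $z^1$. Finally, pairs from the tail of $z^1$ satisfy the second requirement at the tail levels of $z'$ by the choice of $\beta$. So $z^1 \cup z'$ is good, a contradiction.

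By Lemma \ref{proper} and $\BPFA$, there are an uncountable $Y_0 \subseteq X$ and $g : {}^{<\omega}2 \to 2$ with $c(x,y) = g(r_x \meet r_y)$ for $x \prec y$ in $Y_0$. The map $\{r_x,r_y\} \mapsto g(r_x \meet r_y)$ is a continuous $2$-coloring of pairs of reals. An uncountable homogeneous set for such a coloring can be added by proper forcing (\cite{ARS}; see also \cite[Chapter 8]{T89}), and so exists by $\BPFA$.
\end{proof}

\section{The Main Results} \label{main section}

We can now assemble the three reductions.

\begin{proof}[Proof of Theorem \ref{main}]
A binary partition tree for $(X,<_2)$ is an Aronszajn tree $T \subseteq {}^{<\omega_1}2$ (see \cite{T84}), and it is special by $\BPFA$. The points of $X$ correspond to pairwise incomparable nodes $t_x$ whose lexicographic order is $<_2$. Choose $r_x \in {}^\omega 2$ whose lexicographic order is $<_1$. Pass to an uncountable set on which $\Ht(t_x)$ increases with $<_0$, and identify it with $\omega_1$ by means of $<_0$. We are then in the setting of the previous sections, and the basic triple is $(<,<_R,<_T)$.

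By treating the colors one at a time, we may assume that $c$ is $2$-valued. Proposition \ref{locally constant} gives a locally constant $c^+$ of finite VC dimension on an uncountable set, which agrees with $c$ on pairs $x < y$. By Propositions \ref{two meets} and \ref{constant}, there is an uncountable subset on which $c^+$ is constant on the pairs with $x <_T y$ and $x <_R y$. Interchanging $0$ and $1$ in all nodes of $T$, or in all the reals $r_x$, reverses the corresponding order and preserves local constancy. So after three more applications, $c^+(x,y)$ depends only on how $x$ and $y$ compare in $<_T$ and $<_R$. The same is then true of $c(x,y)$ for $x < y$. Repeat the argument within the resulting set for the transpose of $c$.
\end{proof}

Corollary \ref{dichotomy} follows, since Boolean combinations of linear orders have finite VC dimension. For the remaining corollaries we need to know that the three orders cannot be simplified further.

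\begin{lem} \label{patterns}
If $X$ carries a basic triple and $Y \subseteq X$ is uncountable, then every finite set with three linear orders embeds into $(Y,<_0,<_1,<_2)$.
\end{lem}

\begin{proof}
Represent the orders as above and fix $n$. There are uncountably many $t \in T$ for which $Y_t$ is uncountable. For each of them there are pairwise incomparable $s_0,\ldots,s_{n-1} \in {}^{<\omega}2$, each extended by $r_y$ for uncountably many $y \in Y_t$. The same sequences work for uncountably many $t$, and hence for pairwise incomparable $u_0,\ldots,u_{n-1}$. All $n^2$ sets $\{ y \in Y_{u_j} : s_i \subseteq r_y \}$ are uncountable. The desired $<_1$-order and $<_2$-order select $n$ of these sets, and points can be chosen from them in any $<_0$-order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
A symmetric canonical coloring is determined by the four sign vectors with first coordinate $+$. Conversely, color $\{x,y\}$ with $x <_0 y$ by $\sg(x,y)$. This coloring has finite VC dimension, and by Lemma \ref{patterns} it takes four values on every uncountable set.
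\end{proof}

For $P \subseteq \{+,-\}^3$, let $E_P$ be the irreflexive relation $\{ (x,y) : \sg(x,y) \in P \}$. A \emph{face} of $\{+,-\}^3$ is a set obtained by fixing one or more coordinates.

\begin{lem} \label{faces}
On any uncountable set, $E_P$ is a strict partial order if and only if $P$ is empty or a face. It is a linear order if and only if it is one of $<_0,<_1,<_2$ or the converse of one of them.
\end{lem}

\begin{proof}
A face defines an intersection of linear orders. Conversely, suppose that $E_P$ is a partial order and $u,v \in P$. If $w$ agrees with $u$ and $v$ wherever they agree with each other, Lemma \ref{patterns} gives $x,y,z$ with $\sg(x,y) = u$, $\sg(y,z) = v$, and $\sg(x,z) = w$. So $w \in P$. Hence $P$ is closed under changing any coordinate which is not constant on $P$. As $P$ is not the whole cube, it is a face. The order is linear exactly when $|P| = 4$.
\end{proof}

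\begin{proof}[Proof of Corollary \ref{counts}]
Fix a basic triple on $\omega_1$ in which $<_2$ is Countryman. Let $P^*$ be obtained from $P$ by reversing the sign belonging to $<_1$. We claim that for uncountable $A,B \subseteq \omega_1$, the structures $(A,E_P)$ and $(B,E_Q)$ are near if and only if $Q \in \{P,P^*\}$.

Let $f$ be an injection from an uncountable subset of $A$ into $B$. It preserves $<_0$ on an uncountable set. Apply Theorem \ref{main} and Lemma \ref{faces} to the pullbacks of $<_1$ and $<_2$ under $f$. On a smaller uncountable set, each pullback is one of the three orders or a converse. The real one must be $<_1$ or its converse. The Aronszajn one must be $<_2$ or its converse, and the converse is excluded because $<_2$ is Countryman. So on an uncountable set, $f$ preserves $<_0$ and $<_2$ and either preserves or reverses $<_1$. Both possibilities occur for suitable $f$, since $\BPFA$ implies that all $\omega_1$-dense sets of reals are isomorphic \cite{Bau}. The claim now follows from Lemma \ref{patterns}.

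By Theorem \ref{main}, every uncountable irreflexive relation of finite VC dimension contains a copy of some $(A,E_P)$ with $A$ uncountable. By the claim it is near $(\omega_1,E_P)$, and two relations which yield the same set $\{P,P^*\}$ are near each other. Structures $(\omega_1,E_P)$ with different sets $\{P,P^*\}$ are far. It remains to count these sets. By Lemmas \ref{patterns} and \ref{faces}, the counts are as follows.
\begin{center}
\begin{tabular}{llccc}
class & condition on $P$ & sets $P$ & with $P = P^*$ & sets $\{P,P^*\}$ \\ \hline
graphs & $-P = P$ & $16$ & $4$ & $10$ \\
tournaments & $-P$ is the complement of $P$ & $16$ & $4$ & $10$ \\
partial orders & empty or a face & $27$ & $9$ & $18$ \\
linear orders & a face of size $4$ & $6$ & $4$ & $5$
\end{tabular}
\end{center}
This completes the proof.
\end{proof}

Some additional axiom is necessary for Theorem \ref{main}. Indeed, apply its conclusion to an Aronszajn line, using a basic triple in which $<_2$ is Countryman. By Lemma \ref{faces}, the line has a Countryman suborder, which is false for a Suslin line.

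\section{Open Problems}

Our arguments concern pairs. For longer tuples the meets can themselves be compared, so any canonical form must involve more than three linear orders.

\begin{question}
Assume $\textsf{PFA}$ and let $n \ge 3$. Consider the finite colorings of $[\omega_1]^n$ which have finite VC dimension for every partition of the variables. Is there a number $k_n$ such that each of them takes at most $k_n$ values on the $n$-element subsets of some uncountable set?
\end{question}

We applied $\BPFA$ several times beyond its use in Theorem \ref{five}.

\begin{question}
Does the conclusion of Theorem \ref{main} follow from the existence of a five element basis for the uncountable linear orders together with $\textsf{MA}_{\omega_1}$ and the Open Coloring Axiom?
\end{question}

\end{document}
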